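\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\BS}{\mathrm{BS}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}

\title[Baumslag--Solitar groups]{Uniform measure equivalence of Baumslag--Solitar groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Baumslag--Solitar groups $\BS(p,q)$ with $2\le p<|q|$ form a single quasi-isometry class, and were recently shown to form a single measure equivalence class. We prove that one coupling can witness both facts: these groups are all uniformly measure equivalent. This completes the classification of Baumslag--Solitar groups up to uniform measure equivalence, and that of the non-solvable ones up to integrable measure equivalence. More generally, we determine when two non-solvable, non-unimodular graphs of $\Z^n$'s are uniformly measure equivalent. An ergodic argument of Das and Tessera produces an obstruction, and we show that there is no other. The obstruction vanishes for $n=1$. For $n=6$ it separates two groups which are both quasi-isometric and measure equivalent.
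\end{abstract}

\maketitle

\section{Introduction}

Gromov \cite{Gr} observed that two finitely generated groups are \emph{quasi-isometric} (QI) exactly when they have commuting proper cocompact actions on a locally compact space. He defined \emph{measure equivalence} (ME) by replacing that space with a measure space. Neither relation implies the other. \emph{Uniform measure equivalence} (UME) asks for a coupling which is of both kinds at once, and Shalom \cite{Sh} showed that quasi-isometric amenable groups always have one. Between ME and UME lie the relations of $L^p$-measure equivalence, which already retain much geometry for $p=1$; see \cite{BFS,Au,DKLMT}.

For non-amenable groups, knowing both QI and ME says little about these finer relations. Das and Tessera \cite{DT} proved that the canonical central extension of a surface group is not $L^1$-ME to the trivial extension, although the two are QI and ME. In this paper we settle the same compatibility problem for Baumslag--Solitar groups. The answer is positive for the classical groups, and negative in general for their analogues of higher rank.

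\subsection{Graphs of free abelian groups}
A \emph{generalized Baumslag--Solitar group} (GBS group) of rank $n\geq1$ is the fundamental group $\Gamma$ of a finite connected graph of groups $\GG$ whose vertex and edge groups are all $\Z^n$. We orient the edges. An edge $e$ comes with two integral matrices $i_e,j_e$, which embed its group in the groups at its origin $o(e)$ and at its terminus $t(e)$. Put
$$p_e=|\det i_e|,\qquad q_e=|\det j_e|,\qquad h(e)=i_ej_e^{-1}.$$
Multiplying $h$ along closed paths at a base vertex gives a homomorphism $\rho:\Gamma\to\GL_n(\Q)$. It describes how $\Gamma$ commensurates the base vertex group. We call $\Lambda=\rho(\Gamma)$ the \emph{holonomy group}, and we say that $\Gamma$ is \emph{unimodular} if $|\det|=1$ on $\Lambda$.

A single loop in rank one gives $\BS(p,q)=\langle a,t\mid ta^qt^{-1}=a^p\rangle$, where we may assume $1\le p\le|q|$. This group is solvable exactly when $p=1$, and unimodular exactly when $p=|q|$.

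\subsection{The two known classifications}
Farb and Mosher \cite{FM1} classified the groups $\BS(1,q)$ up to QI. Whyte \cite{Wh1} proved that the non-solvable GBS groups of rank one form two QI classes: the unimodular ones, which are commensurable with $F_2\times\Z$, and all the others.

The solvable groups $\BS(1,q)$ are all ME by \cite{OW}. Kida \cite{Ki} showed that the two non-solvable families of Baumslag--Solitar groups are not ME to each other. He and Houdayer--Raum \cite{HR} also proved rigidity results for couplings satisfying ergodicity assumptions. Recently Gaboriau, Poulin, Tserunyan, Tucker-Drob and Wr\'obel \cite{GPTTW} completed the ME classification by showing that the groups with $2\le p<|q|$ are all ME. As far as we know, it was open whether $\BS(2,3)$ and $\BS(2,5)$, say, admit even an integrable coupling.

In higher rank we shall use, for applications only, the following part of the main theorem of \cite{Wh2}. \emph{Two non-solvable, non-unimodular GBS groups of rank $n$ are QI if and only if their holonomy groups are, after conjugation in $\GL_n(\R)$, at finite Hausdorff distance.} The latter condition means that $\Lambda\subset\Lambda'C$ and $\Lambda'\subset\Lambda C$ for some compact set $C$.

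\subsection{Uniform couplings}
A \emph{coupling} of $\Gamma$ and $\Gamma'$ is a non-zero standard $\sigma$-finite measure space $\Omega$ with a measure-preserving action of $\Gamma\times\Gamma'$, such that $\Gamma$ and $\Gamma'$ act freely with fundamental domains $D$ and $D'$ of finite measure. It is \emph{uniform} if $D$ and $D'$ can be chosen so that every translate of $D\cup D'$ is covered by finitely many $\Gamma$-translates of $D$, and by finitely many $\Gamma'$-translates of $D'$. In the language of \cite{DKLMT}, this is a mutually cobounded $L^\infty$-coupling.

The groups are UME if they have a uniform coupling. This relation contains commensurability, and it is transitive by composition of couplings. It implies QI (see \S\ref{ss:drift}), and it implies $L^p$-ME for every $p\le\infty$.

\subsection{Main results}
Our first theorem implies both the flexibility theorem of \cite{Wh1} and that of \cite{GPTTW}. Its proof uses neither.

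\begin{thm}\label{thm:BS}
All non-solvable, non-unimodular GBS groups of rank one are UME. In particular, so are all the groups $\BS(p,q)$ with $2\le p<|q|$.
\end{thm}

Together with the results of \cite{Sh,Wh1,Ki} recalled above, this gives the following.

\begin{cor}
Two GBS groups of rank one are UME if and only if they are QI. For every $0\le r\le\infty$, the non-solvable Baumslag--Solitar groups form exactly two $L^r$-ME classes.
\end{cor}

Theorem \ref{thm:BS} is a case of a criterion valid in every rank. Two finite measures $\alpha,\beta$ on a $G$-space are \emph{equidecomposable under $G$} if $\alpha=\sum\alpha_i$ and $\beta=\sum g_i\alpha_i$ for finitely many measures $\alpha_i$ and elements $g_i\in G$. Taking common refinements shows that this is an equivalence relation.

\begin{defn}\label{def:coupled}
Two countable subgroups $\Lambda,\Lambda'$ of $\GL_n(\R)$ are \emph{coupled} if there are non-zero, finite, compactly supported measures $\varphi,\varphi'$ on $\GL_n(\R)$, each bounded by a multiple of the other, such that:
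\begin{enumerate}
\item for every $g\in\Lambda$, the measures $\varphi g$ and $\varphi$ are equidecomposable under left multiplication by $\Lambda'$;
\item for every $g'\in\Lambda'$, the measures $g'\varphi'$ and $\varphi'$ are equidecomposable under right multiplication by $\Lambda$.
\end{enumerate}
\end{defn}

This condition depends only on the conjugacy classes of the two groups. It takes a simpler form when they are discrete (Proposition \ref{prop:discrete}).

\begin{thm}\label{thm:main}
Two non-solvable, non-unimodular GBS groups of rank $n$ are UME if and only if their holonomy groups are coupled.
\end{thm}

The restriction to rank one in Theorem \ref{thm:BS} cannot be replaced by the assumption that the groups are QI and ME.

\begin{thm}\label{thm:example}
There are two non-solvable, non-unimodular GBS groups of rank $6$ which are QI and ME, but not UME.
\end{thm}

The two halves of Theorem \ref{thm:main} rest on different ideas, which we now describe.

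\subsection{The drift of a coupling}
The argument of \cite{DT} has three steps. The coupling is shown to match the two centers. The tautological $1$-cocycle of one center is then induced to the other group. Finally, its growth along the center is computed with the ergodic theorem. We run this argument with the commensurated subgroup $\Z^n$ in place of the center. The growth rate is then a matrix, and it intertwines the holonomies.

\begin{prop}\label{prop:drift}
Let $\Omega$ be a uniform coupling of two non-solvable GBS groups $\Gamma,\Gamma'$ of rank $n$. There is a measurable map $\Phi:\Omega\to\GL_n(\R)$, sending $D\cup D'$ into a compact set, such that
$$\Phi((\gamma,\gamma')\omega)=\rho'(\gamma')\,\Phi(\omega)\,\rho(\gamma)^{-1}.$$
\end{prop}

\subsection{Changing the basis of a free groupoid}
Proposition \ref{prop:drift} shows what a uniform coupling should look like: a random quasi-isometry of the Bass--Serre trees, together with an affine map of $\R^n$ whose linear part is $\Phi$. We obtain such an object from a measured free groupoid with two bases at bounded distance from each other.

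Several ingredients have earlier sources. The non-singular groupoid obtained by dividing out a vertex group appears in \cite{Ki,HR}, and the affine action on $\R^n$ in \cite{CV}. Sliding edges is the measured form of Nielsen's moves, familiar from the theory of cost \cite{Ga}. Lemma \ref{lem:absorb} is a Ponzi scheme in the sense of Block and Weinberger \cite{BW}. It is a bounded counterpart of Poulin's discovery \cite{Po} that rank is not an orbit equivalence invariant of type III actions of free groups.

\subsection{Organization}
In \S\ref{sec:drift} we prove Proposition \ref{prop:drift} and the ``only if'' part of Theorem \ref{thm:main}. In \S\ref{sec:net} we build couplings from free groupoids. Theorems \ref{thm:main} and \ref{thm:BS} are completed in \S\ref{sec:main}, and Theorem \ref{thm:example} is proved in \S\ref{sec:example}. Discrete holonomy groups are treated in \S\ref{sec:further}.

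\section{Induced cocycles and holonomy}\label{sec:drift}

Let $T$ be the Bass--Serre tree of $\GG$, with base vertex $v_0$, and let $A=\Z^n$ be the stabilizer of $v_0$. The \emph{type} of a vertex, edge or path of $T$ is its image in $\GG$. Extend $h$ multiplicatively to paths, with $h(\bar e)=h(e)^{-1}$, and put $H(v)=h([v_0,v])$. Then $H(\gamma v)=\rho(\gamma)H(v)$.

The group $\Gamma$ acts affinely on $\R^n$ with linear part $\rho$. To see this, lift a maximal subtree of $\GG$ to $T$. Let an element $a\in\Z^n$ of the group at a lifted vertex $v$ translate by $H(v)a$, and let the stable letters act linearly. The defining relations of $\Gamma$ are satisfied. Every vertex stabilizer acts as a lattice of translations, so $\Gamma$ acts freely, properly and cocompactly on $V(T)\times\R^n$. The tautological cocycle is $\tau(\gamma)=\gamma\cdot0$. Objects attached to $\Gamma'$ carry a prime.

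\subsection{Proof of Proposition \ref{prop:drift}}\label{ss:drift}
Let $\pi:\Omega\to\Gamma'$ be the $\Gamma'$-equivariant map with $\pi^{-1}(1)=D'$, and put $q_\omega(\gamma)=\pi(\gamma^{-1}\omega)$. Since the coupling is uniform, $\pi(\omega)^{-1}\pi(\gamma\omega)$ takes finitely many values for each $\gamma$. Hence the maps $q_\omega:\Gamma\to\Gamma'$ are uniformly Lipschitz. The maps defined symmetrically from $D$ are coarse inverses, because each fundamental domain is covered by finitely many translates of the other. So the $q_\omega$ are quasi-isometries with uniform constants.

Both trees have infinitely many ends, as the groups are not solvable. We may therefore apply a theorem of Farb and Mosher (\cite[\S7]{FM2}, see also \cite{MSW}): \emph{a quasi-isometry $\Gamma\to\Gamma'$ sends $A$ to within bounded Hausdorff distance of a left coset of $A'$, with a bound depending only on the groups and on the quasi-isometry constants.}

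For $\omega\in D'$ we have $q_\omega(1)=1$. Since $A'$ is commensurated, $q_\omega(A)$ is at uniformly bounded Hausdorff distance from $A'$ itself. This has two consequences. First, there is a finite set $E\subset\Gamma'$ such that
$$U:=(A\times A')D'\subset A'ED'.$$
In particular $U/A'$ has finite measure. Second, $a\mapsto\tau'(q_\omega(a))$ is a coarse equivalence $\Z^n\to\R^n$, uniformly in $\omega\in D'$. It is thus a quasi-isometry for the Euclidean metrics, with uniform constants.

We now induce $\tau'$. Put $\psi=\tau'\circ\pi$ and
$$B(\gamma,\omega)=\psi(\gamma^{-1}\omega)-\psi(\omega)=\rho'(\pi(\omega))\,\tau'\big(\pi(\omega)^{-1}\pi(\gamma^{-1}\omega)\big).$$
Then $B(\gamma,\gamma'\omega)=\rho'(\gamma')B(\gamma,\omega)$. For each $\gamma$, the function $B(\gamma,\cdot)$ is $A'$-invariant, and it is bounded on $U$. Birkhoff's theorem on $U/A'$ shows that for $a\in A$ the limit
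$$\Phi(\omega)a=\lim_{k\to\infty}\frac1kB(a^k,\omega)$$
exists almost everywhere on $U$. Since $A$ is abelian, replacing $\omega$ by an $A$-translate changes $B(a^k,\omega)$ by a bounded amount. The limit is therefore $A$-invariant, so it is the conditional expectation of $B(a,\cdot)$ on the $A$-invariant sets. In particular it is additive in $a$, and $\Phi(\omega)$ is a matrix. By the second consequence above, $\Phi$ and $\Phi^{-1}$ are bounded on $D'$.

Translating by $\Gamma'$, we see that the limit exists on all of $\Omega$ and that $\Phi(\gamma'\omega)=\rho'(\gamma')\Phi(\omega)$. So $\Phi(D)$ is also relatively compact.

Finally, let $\gamma\in\Gamma$ and $\omega\in D'$. For $a$ in a finite index subgroup of $A$, the element $\gamma a\gamma^{-1}$ lies in $A$ and equals $\rho(\gamma)a$. We have
$$B(\gamma a^k\gamma^{-1},\gamma\omega)-B(a^k,\omega)=B(\gamma^{-1},a^{-k}\omega)-B(\gamma^{-1},\omega),$$
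which is bounded in $k$. Hence $\Phi(\gamma\omega)\rho(\gamma)=\Phi(\omega)$. \qed

\subsection{Coupled holonomy groups}
We shall use the following construction three times. Let $G$ and $G'$ have commuting free actions preserving a measure $\nu$. Suppose that a set $Y$ of finite measure meets every $G$-orbit and every $G'$-orbit. Suppose also that each translate of $Y$ meets only finitely many $G$-translates and finitely many $G'$-translates of $Y$. Put
\begin{equation}\label{eq:weights}
d\varphi(\omega)=\frac{1_Y(\omega)}{\#(Y\cap G'\omega)}\,d\nu(\omega),\qquad
d\varphi'(\omega)=\frac{1_Y(\omega)}{\#(Y\cap G\omega)}\,d\nu(\omega).
\end{equation}
The denominators are bounded, so each of these measures is bounded by a multiple of the other. For $g\in G$, the densities $w$ of $\varphi$ and $w_1$ of its translate by $g$ both sum to $1$ on every $G'$-orbit. Only finitely many of the functions $w(\omega)w_1(g'\omega)$, $g'\in G'$, are non-zero. They are the densities of the pieces of an equidecomposition of these two measures under $G'$. The symmetric statement holds for $\varphi'$.

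Apply this to a uniform coupling, with $Y=D\cup D'$, and push the two measures forward by $\Phi$. This shows that $\Lambda$ and $\Lambda'$ are coupled, which is the ``only if'' part of Theorem \ref{thm:main}.

\begin{lem}\label{lem:lattice}
If $\Lambda$ and $\Lambda'$ lie in a closed subgroup $L$ of $\GL_n(\R)$ and each contains a cocompact lattice of $L$, then they are coupled.
\end{lem}
\begin{proof}
Use (\ref{eq:weights}) for the two lattices, acting on the right and on the left of $L$. Here $\nu$ is the bi-invariant Haar measure and $Y$ is a large compact set. The argument above applies to the translates of $\varphi$ and $\varphi'$ by any element of $L$.
\end{proof}

\begin{lem}\label{lem:index}
If $\Lambda$ and $\Lambda'$ are coupled, so are their finite index subgroups.
\end{lem}
\begin{proof}
By symmetry it is enough to shrink $\Lambda$. Write $\Lambda=\bigsqcup g_j\Lambda_0$, and replace $\varphi,\varphi'$ by $\sum\varphi g_j$ and $\sum\varphi'g_j$. Condition (1) of Definition \ref{def:coupled} clearly persists. If $\alpha$ and $\beta$ are equidecomposable under $\Lambda$, then $\sum\alpha g_j$ and $\sum\beta g_j$ are equidecomposable under $\Lambda_0$, because $\Lambda$ permutes the cosets $g_j\Lambda_0$. This gives condition (2).
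\end{proof}

\section{Free groupoids and couplings}\label{sec:net}

\subsection{Networks}
Let $(X,\mu)$ be a standard Borel space with a non-zero finite measure. A \emph{network} over $X$ consists of a standard Borel set $S$ of oriented edges and Borel maps $o,t:S\to X$ and $h:S\to\GL_n(\R)$. We require that the fibers of $o$ and $t$ have bounded cardinality, that $h$ have relatively compact range, and that
\begin{equation}\label{eq:mass}
o^*\mu=|\det h|\;t^*\mu .
\end{equation}
Here $o^*\mu(W)=\int\#(W\cap o^{-1}(x))\,d\mu(x)$, and $t^*\mu$ is defined in the same way. Loops and multiple edges are allowed.

We write $\FF(S)$ for the free groupoid of reduced edge paths, and we extend the holonomy $h$ to it multiplicatively. By the chain rule, (\ref{eq:mass}) holds on $\FF(S)$. In particular the saturation of a null set is null, and we discard such sets without comment.

A network is \emph{modelled on $\GG$} if its vertices and edges are given types by a Borel graph morphism to $\GG$ with the following properties. An edge of type $e$ has holonomy $h(e)$. Every vertex of type $o(e)$ is the origin of exactly $p_e$ edges of type $e$. Every vertex of type $t(e)$ is the terminus of exactly $q_e$ edges of type $e$.

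Two networks $(X,\mu,S,h)$ and $(X',\mu',S',h')$ are \emph{comparable} if we are given:
\begin{enumerate}
\item a Borel set $Y$ contained in both $X$ and $X'$, at bounded distance from every vertex of either network;
\item a Borel isomorphism $\iota:\FF(S)|_Y\to\FF(S')|_Y$, equal to the identity on $Y$, such that $\iota$ and $\iota^{-1}$ send paths of bounded length to paths of bounded length;
\item a Borel map $f:Y\to\GL_n(\R)$ with relatively compact range, such that $\mu'=|\det f|\,\mu$ on $Y$ and
\begin{equation}\label{eq:gauge}
h'(\iota c)=f(o(c))\,h(c)\,f(t(c))^{-1}.
\end{equation}
\end{enumerate}
Note that changing $(\mu,h)$ by the formulas in (3) preserves (\ref{eq:mass}).

We shall use two operations, both of which produce a comparable network with $f=1$.

\emph{Sliding.} Keep a Borel subset of the edges fixed, and replace each other edge $e$ by $c_1ec_2$. Here $c_1,c_2$ are paths of bounded length in the fixed edges, depending on $e$ in a Borel way. The result is a new basis of the same groupoid. A finite sequence of slides changes the lengths of paths by a bounded factor.

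\emph{Contracting.} Let $J\subset S$ be a spanning forest with components of bounded size, each containing exactly one point of $Y$. Let $c_x$ be the path in $J$ from $Y$ to $x$. Then the paths $c_{o(e)}\,e\,\bar c_{t(e)}$, for $e\in S\setminus J$, form a basis of $\FF(S)|_Y$.

\subsection{From networks to couplings}

\begin{prop}\label{prop:coupling}
If a network modelled on $\GG$ is comparable to a network modelled on $\GG'$, then $\Gamma$ and $\Gamma'$ are UME.
\end{prop}

\begin{proof}
\emph{The space.} A \emph{chart} of the first network is a type-preserving graph morphism $\theta$ from $T$ to it which is bijective on the star of each vertex. If $v\in V(T)$ and $x\in X$ have the same type, the charts with $\theta(v)=x$ form a torsor under the compact group of type-preserving automorphisms of $T$ fixing $v$. So they carry a uniform probability measure. For any chart, $w\mapsto\theta([v,w])$ is a bijection from $V(T)$ onto the set of reduced paths starting at $\theta(v)$.

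Let $\theta,\theta'$ be charts of the two networks with $\theta(v)=\theta'(v')\in Y$. There is a unique bijection $\kappa:\theta^{-1}(Y)\to\theta'^{-1}(Y)$ such that $\kappa(v)=v'$ and
$$\theta'([\kappa u,\kappa w])=\iota\big(\theta([u,w])\big)\qquad\text{for all }u,w\in\theta^{-1}(Y).$$
By (\ref{eq:gauge}), the matrix $H'(\kappa w)f(\theta w)H(w)^{-1}$ does not depend on $w$. Let $\Omega$ be the set of quadruples $(\theta,\theta',\kappa,F)$, where $(\theta,\theta',\kappa)$ arises in this way and $F$ is an affine map of $\R^n$ with that matrix as its linear part. The groups act by
$$(\gamma,\gamma')(\theta,\theta',\kappa,F)=(\theta\gamma^{-1},\ \theta'\gamma'^{-1},\ \gamma'\kappa\gamma^{-1},\ \gamma'F\gamma^{-1}).$$

\emph{The measure.} The countably many sets $\Omega_{v,v'}=\{\kappa(v)=v'\}$ cover $\Omega$. Define a measure on $\Omega_{v,v'}$ as follows. The point $y=\theta(v)=\theta'(v')$ is distributed by the restriction of $\mu$ to the points of $Y$ having the correct types. Given $y$, the two charts are independent and uniform. The vector $\xi_{v'}=H'(v')^{-1}F(0)$ is distributed by Lebesgue measure. The element $(\gamma,\gamma')$ carries this measure to the one on $\Omega_{\gamma v,\gamma'v'}$, since it acts on the last coordinate by a translation depending only on $y$.

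We check that these measures agree on overlaps. Let $N(v,w)$ be the number of segments of $T$ which start at $v$ and have the type of $[v,w]$. Then
\begin{equation}\label{eq:count}
N(v,w)/N(w,v)=|\det h([v,w])|.
\end{equation}
Indeed, an edge of type $e$ contributes a factor $p_e$ to one count and a factor $q_e$ to the other. The only correction occurs at a vertex where the sequence of types backtracks. There the two counts have equal factors, and both are decreased by one.

A point of $\Omega_{v,v'}\cap\Omega_{w,w'}$ determines the path $c=\theta([v,w])$. This is any element of $\FF(S)|_Y$ of the type of $[v,w]$ such that $\iota c$ has the type of $[v',w']$. Given $c$, the charts are independent uniform extensions of $c$ and $\iota c$, for either measure. The two distributions of $(c,F(0))$ are
$$\frac{o^*\mu}{N(v,w)}\otimes\frac{d\xi_{v'}}{N'(v',w')}\qquad\text{and}\qquad\frac{t^*\mu}{N(w,v)}\otimes\frac{d\xi_{w'}}{N'(w',v')}.$$
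The first factors agree by (\ref{eq:mass}) and (\ref{eq:count}). The second factors agree by (\ref{eq:count}) and the relation $\xi_{v'}=h'([v',w'])\xi_{w'}$. We have thus defined a non-zero invariant measure on $\Omega$.

\emph{Uniformity.} Call a subset of $\Omega$ \emph{bounded} if it lies in a finite union of sets $\Omega_{v,v'}$ and $F(0)$ is bounded on it. On such a union the linear part of $F$ stays in a compact subset of $\GL_n(\R)$, so it is equivalent to bound $F^{-1}(0)$. Bounded sets have finite measure, and their translates are bounded.

Let $v(\omega)$ be a vertex of $\theta^{-1}(Y)$ nearest to $v_0$, with ties broken by a fixed enumeration. By condition (1) it takes finitely many values. The map
$$\Omega\to V(T')\times\R^n,\qquad\omega\mapsto\big(\kappa(v(\omega)),F(0)\big),$$
is $\Gamma'$-equivariant. Preimages of relatively compact sets are bounded. By condition (2), images of bounded sets are relatively compact. Since $\Gamma'$ acts freely, properly and cocompactly on the target, it has a bounded fundamental domain in $\Omega$, and finitely many translates of this domain cover any bounded set. The same holds for $\Gamma$, using $\kappa^{-1}$ and $F^{-1}$. So $\Omega$ is a uniform coupling.
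\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:BS}}\label{sec:main}

A \emph{rose} is a graph of $\Z^n$'s with one vertex. If $\GG$ is a rose, let $\GG[m]$ be obtained by adding $m$ loops with $i_e=j_e=1$, and let $\Gamma[m]$ be its fundamental group. The holonomy group of $\Gamma[m]$ does not depend on $m$. Given a bounded Borel function $m:X\to\mathbf N$, we write $\LL(m)$ for the network with $m(x)$ loops of trivial holonomy at each $x\in X$. We put $[r]=\{1,\dots,r\}$.

\subsection{Reduction to roses}
The following lemma is the only step of the construction which uses non-solvability.

\begin{lem}\label{lem:rose}
A non-solvable, non-unimodular GBS group $\Gamma$ is UME to $\Gamma_0[m]$ for some $m\ge1$ and some rose $\GG_0$ whose holonomy group has finite index in $\Lambda$.
\end{lem}

\begin{proof}
Let $N$ be the normal subgroup generated by the vertex stabilizers. We claim that $N$ contains an element which is hyperbolic on $T$. Otherwise $N$ fixes a vertex or a unique end. In the first case $N$ is a normal vertex stabilizer, so $\Lambda$ preserves a lattice and $\Gamma$ is unimodular. In the second case $\Gamma$ fixes that end. The kernel of its Busemann character is then an increasing union of abelian groups, so $\Gamma$ is solvable. This proves the claim.

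Now $N$ is the fundamental group of the pull-back of $\GG$ to the universal cover of its underlying graph. A hyperbolic element of $N$ is carried by a finite subtree, which embeds in some finite cover of the graph. After passing to a finite index subgroup of $\Gamma$, we may therefore assume that $\GG$ has a maximal subtree $\mathbb T$ whose own Bass--Serre tree contains a line. For a vertex $v$ of $\GG$, write $H(v)$ for the holonomy of the path in $\mathbb T$ from the base vertex to $v$.

Choose positive integers $n_v$ proportional to $|\det H(v)|$. Then $n_{o(e)}p_e=n_{t(e)}q_e$ for every $e$ in $\mathbb T$. By pairing half-edges we can build a finite graph $K$ over $\mathbb T$, with $n_v$ vertices of type $v$ and with valences $p_e,q_e$. Replace $K$ by a connected component; the numbers $n_v$ keep their ratios. The universal cover of $K$ contains a line, so $K$ has first Betti number $m\ge1$. Passing to a connected cyclic cover, we can make all the $n_v$ as divisible as we like.

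Let $X=V(K)\times[0,1)$, where an interval of type $v$ carries Lebesgue measure divided by $n_v$. The set $X_v$ of points of type $v$ has measure one. As edges with types in $\mathbb T$ take $E(K)\times[0,1)$. For $e\notin\mathbb T$, define the edges of type $e$ by any isomorphism
$$X_{o(e)}\times[p_e]\cong X_{t(e)}\times[q_e]$$
of the normalized measure spaces. Both kinds of edges satisfy (\ref{eq:mass}), so we have a network modelled on $\GG$.

Fix a spanning tree of $K$ and a vertex $k_0$ over the base vertex. Contract the corresponding forest onto $\{k_0\}\times[0,1)$. The remaining edges of $K$ give $\LL(m)$. An edge $e\notin\mathbb T$ gives a family of edges with constant holonomy and constant valences
$$g_e=H(o(e))\,h(e)\,H(t(e))^{-1},\qquad P_e=n_{o(e)}p_e,\qquad Q_e=n_{t(e)}q_e.$$
The $g_e$ generate the holonomy group, and $P_e/Q_e=|\det g_e|$. As $P_e$ is highly divisible, $\Z^n\cap g_e\Z^n$ has a subgroup of index $P_e$ in $\Z^n$. Its image under $g_e^{-1}$ has index $Q_e$. These pairs of inclusions define a rose $\GG_0$, and the contracted network is modelled on $\GG_0[m]$. Proposition \ref{prop:coupling} concludes the proof.
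\end{proof}

\subsection{Absorbing loops}
Say that a network $S$ over $X$ is \emph{$r$-compressible} if there is a Borel injection $X\times[r+1]\to X\times[r]$ which moves the first coordinate a bounded distance in $S$.

A network modelled on a non-unimodular rose is $r$-compressible for some $r$. Indeed, some loop $e$ has $p_e\ne q_e$. Numbering the edges of type $e$ at their origins and at their termini gives a bijection $X\times[p_e]\cong X\times[q_e]$.

\begin{lem}\label{lem:absorb}
If $S$ is $r$-compressible and $m\ge r$ is a bounded Borel function, then $S\sqcup\LL(m)$ can be slid to $S\sqcup\LL(r)$.
\end{lem}
\begin{proof}
Iterating the compression, we inject $\{(x,i):i\le m(x)\}$ into $X\times[r]$ with bounded displacement. There is an inclusion in the other direction. The Schr\"oder--Bernstein argument gives a Borel bijection which agrees at each point with the injection or with the identity, so it has bounded displacement. For each loop $\lambda$, choose a path $c$ in $S$ realizing this displacement, and replace $\lambda$ by $\bar c\lambda c$. The holonomy remains trivial.
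\end{proof}

\begin{cor}\label{cor:m}
For a non-unimodular rose, the groups $\Gamma[m]$ with $m\ge1$ are all UME.
\end{cor}
\begin{proof}
Let $X=[0,1)$. For each loop $e$ take one edge for every $s\in[0,1)$, from $p_es$ to $q_es$ modulo $1$. This network is modelled on $\GG$. Suppose that $p_e<q_e$ for some $e$; the case $p_e>q_e$ is symmetric. Identify $X\times[q_e]$ with $[0,q_e)$. Multiplication by $p_e/q_e$ is then an injection which moves the first coordinate along an edge. Some power of it maps $[0,q_e)$ into $[0,1)$. So the network is $1$-compressible, and we apply Lemma \ref{lem:absorb} and Proposition \ref{prop:coupling}.
\end{proof}

The next lemma says that, in the presence of enough loops, extra edges are invisible as long as they bring no new holonomy.

\begin{lem}\label{lem:straighten}
Let $S$ be modelled on a non-unimodular rose $\GG$ with holonomy group $\Lambda$. Let $R$ be a network over the same measure space, whose holonomy takes finitely many values, all in $\Lambda$. Then there are $M,k\ge1$ such that, for every bounded Borel function $m\ge M$, the network $S\sqcup R\sqcup\LL(m)$ can be slid to a network modelled on $\GG[k]$.
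\end{lem}

\begin{proof}
Every word in the loops of $\GG$ can be read along a path of $S$ starting at any vertex. Sliding the terminus of each $e\in R$ along such a path with holonomy $h(e)^{-1}$, we may assume that $h=1$ on $R$.

The valence of $R$ is bounded. By \cite{KST}, $R$ has a finite Borel partition $R_1,\dots,R_l$ such that distinct edges of the same part have no common endpoint. Suppose that $S$ is $r$-compressible, and put $M=k=l+r$.

We enlarge each $R_j$ as follows. At every vertex which is not the origin of an edge of $R_j$, take one loop $\lambda$ out of $\LL(m)$. If the vertex is the terminus of some $e\in R_j$, slide $\lambda$ to $\lambda\bar e$, which runs from $t(e)$ to $o(e)$. Otherwise leave $\lambda$ as it is. Add the resulting edges to $R_j$. Every vertex is now the origin of exactly one edge of $R_j$ and the terminus of exactly one, and the holonomy is still trivial.

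At least $r$ loops remain at each vertex, and Lemma \ref{lem:absorb} reduces them to $\LL(r)$. The resulting network is modelled on $\GG[l+r]$.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm:main}}
Suppose that $\Lambda$ and $\Lambda'$ are coupled. By Lemmas \ref{lem:index} and \ref{lem:rose} and Corollary \ref{cor:m}, it suffices to prove the following: if two non-unimodular roses $\GG,\GG'$ have coupled holonomy groups, then $\Gamma[k]$ and $\Gamma'[k']$ are UME for \emph{some} $k,k'\ge1$. We shall build one network which contains a model of each rose.

Write $d\varphi'(b)=\ell(b)|\det b|\,d\varphi(b)$. After multiplying $\varphi'$ by a constant, we may assume that $\ell$ is bounded and $\ell\ge1$. Put
$$X'=\{(b,u):b\in\operatorname{supp}\varphi,\ 0\le u<\ell(b)\},\qquad X=\{(b,u)\in X':u<1\}.$$
On $X'$ let
$$\mu=\varphi\otimes du,\qquad f(b,u)=b,\qquad\mu'=|\det f|\,\mu.$$
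Then $f$ sends $\mu|_X$ to $\varphi$ and $\mu'$ to $\varphi'$. An edge from $(b,u)$ to $(b_1,u_1)$ will have two holonomies $h$ and $h'$, related by $h'=bhb_1^{-1}$. Condition (\ref{eq:mass}) holds for $(\mu,h)$ if and only if it holds for $(\mu',h')$.

We first construct a network $S$ over $X$ which is modelled on $\GG$ for $(\mu,h)$. Let $e$ be a loop of $\GG$ and put $g=h(e)$. Definition \ref{def:coupled} gives finite decompositions
$$\varphi=\sum_i\varphi_i=\sum_i g'_i\varphi_ig,\qquad g_i'\in\Lambda'.$$
Divide the measures of $X\times[p_e]$ and $X\times[q_e]$ by $p_e$ and $q_e$ respectively. Each space is then a bundle of unit intervals over $(\GL_n(\R),\varphi)$. In the first bundle, cut each interval into pieces of lengths $d\varphi_i/d\varphi$. In the second, cut it into pieces of lengths $d(g_i'\varphi_ig)/d\varphi$. Map the $i$th piece over $b$ affinely onto the $i$th piece over $g_i'bg$. This is an isomorphism of measure spaces. We take its graph as the set of edges of type $e$, with $h=g$. Condition (\ref{eq:mass}) holds because $|\det g|=p_e/q_e$. On the $i$th piece,
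$$h'=b\,g\,(g_i'bg)^{-1}=g_i'^{-1}.$$
So $h'$ takes finitely many values on $S$, all in $\Lambda'$.

Symmetrically, condition (2) of Definition \ref{def:coupled} gives a network $S'$ over $X'$ which is modelled on $\GG'$ for $(\mu',h')$. Its edges with $h'=g'$ go from the fiber over $b$ to fibers over points $g'^{-1}bg_i$, with $g_i\in\Lambda$, and they have $h=g_i$. So $h$ takes finitely many values on $S'$, all in $\Lambda$.

Finally, let $J$ consist of one edge from each $(b,u)\in X'\setminus X$ to $(b,u-\lfloor u\rfloor)$, with $h=h'=1$. For a large constant $M$, consider the network
$$W=S\sqcup S'\sqcup J\sqcup\LL(M)$$
over $X'$.

Using $(\mu',h')$, apply Lemma \ref{lem:straighten} to $S'$ with $R=S\sqcup J$. We obtain a basis of $\FF(W)$ modelled on some $\GG'[k']$.

Using $(\mu,h)$, contract $J$ onto $X$. This gives a basis $S\sqcup R\sqcup\LL(m)$ of $\FF(W)|_X$, where $R$ comes from $S'$ and does not depend on $M$, and where $m\ge M$. By Lemma \ref{lem:straighten} again, it can be slid to a basis modelled on some $\GG[k]$.

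These two networks are comparable, with $Y=X$, with $\iota$ the identity, and with the map $f$ above. By Proposition \ref{prop:coupling}, $\Gamma[k]$ and $\Gamma'[k']$ are UME. \qed

\subsection{Proof of Theorem \ref{thm:BS}}
In rank one, a non-unimodular holonomy group contains an element of absolute value different from $1$. This element generates a cocompact lattice of $\R^\times$. Any two such holonomy groups are therefore coupled by Lemma \ref{lem:lattice}, and Theorem \ref{thm:main} applies. \qed

\section{Proof of Theorem \ref{thm:example}}\label{sec:example}

Like Cornulier and Valette \cite{CV}, we use the fact that quasi-isometries do not distinguish a linear holonomy group from a cocompact triangular subgroup. Let
$$u=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad P=\langle u,\ \mathrm{diag}(2,1),\ \mathrm{diag}(1,2)\rangle,\qquad G=\langle P,\ {}^tu\rangle.$$
By the Iwasawa decomposition, both $P$ and $G$ are at finite Hausdorff distance from the group $G_*=\{g\in\GL_2(\R):\det g\in2^{\Z}\}$.

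Let $\Delta$ be the group of a rose of rank $4$ with one loop for each of the seven given generators of $G\times P$, so that its holonomy group is $G\times P$. For $i=1,2$, put $\chi_i(g_1,g_2)=\log_2\det g_i$ and view $\chi_i$ as a homomorphism $\Delta\to\Z$. Let $\Delta_i=\Z^2\rtimes\Delta$, where $\delta\in\Delta$ acts by $u^{\chi_i(\delta)}$. This is a non-solvable, non-unimodular GBS group of rank $6$, with holonomy group
$$\Lambda_i=\{g_1\oplus g_2\oplus u^{\chi_i(g_1,g_2)}: g_1\in G,\ g_2\in P\}.$$

\emph{The groups are QI.} Up to finite Hausdorff distance, we may let $g_1$ and $g_2$ both range over $G_*$. The two resulting groups are conjugate by the exchange of the first two planes. So Whyte's theorem \cite{Wh2} applies.

\emph{The groups are ME.} Put $Q=\Z\times\Delta$. The group $\Delta_i$ is the central extension of $Q$ obtained by pulling back the integral Heisenberg group along $\mathrm{id}\times\chi_i:Q\to\Z^2$. Let $\Z^2$ act freely on a probability space $Y$, preserving the measure. Its orbits are those of a single aperiodic transformation \cite{OW}. Hence the tautological cocycle $\Z^2\times Y\to\Z^2$ lifts to the Heisenberg group. Pulling back, we get a cocycle $s:Q\times Y\to\Delta_i$ lifting the identity of $Q$.

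On $Y\times\Delta_i$, let $Q$ act by $q(y,x)=(qy,s(q,y)x)$, let $\Z$ act through the kernel of $\Delta_i\to Q$, and let $\Delta_i$ act by right translations. The set $Y\times\{1\}$ is a fundamental domain for both $\Z\times Q$ and $\Delta_i$. So $\Delta_1$ and $\Delta_2$ are both ME to $\Z\times Q$.

\emph{The groups are not UME.} Suppose that $\Lambda_1$ and $\Lambda_2$ are coupled, and let $L$ be the closure of $\Lambda_2$. The image of $\varphi$ in $L\backslash\GL_6(\R)$ is a compactly supported $\Lambda_1$-invariant measure. Let $\mathbf H\supset L$ be the algebraic group of matrices $g_1\oplus g_2\oplus g_3$ with $g_2$ upper triangular and $g_3$ upper unitriangular. By Chevalley's theorem, $\mathbf H\backslash\GL_6(\R)$ embeds equivariantly in the projective space of a rational representation. The generators of $\Lambda_1$ have positive real eigenvalues, and such a matrix fixes all its recurrent points in projective space. By Poincar\'e recurrence, there is therefore a matrix $b$ such that $b\Lambda_1b^{-1}\subset\mathbf H$ and the $\Lambda_1$-orbit of $Lb$ is relatively compact.

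The Zariski closure of $\Lambda_1$ contains $\SL_2(\R)\oplus1\oplus1$. This group is perfect, so its conjugate by $b$ lies in the first factor of $\mathbf H$. Hence $b$ preserves the first plane. Let $z\in\Lambda_1$ be the element which multiplies the second plane by $2$ and fixes the other two. Its conjugate $bzb^{-1}\in\mathbf H$ is trivial on the first plane. It is diagonalizable, so it is also trivial on the third plane. Comparing eigenvalues gives $bzb^{-1}=z$.

It follows that $z^k=l_kc_k$, with $l_k\in L$ and $c_k$ in a compact subset of $\GL_6(\R)$. The second block of $l_k$ has determinant comparable to $4^k$, so its third block is $u^{2k+O(1)}$. But this block is the inverse of the third block of $c_k$, which is bounded. This contradiction and Theorem \ref{thm:main} finish the proof. \qed

\section{Further results}\label{sec:further}

\subsection{Discrete holonomy}

\begin{prop}\label{prop:discrete}
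Two discrete subgroups $\Lambda,\Lambda'$ of $\GL_n(\R)$ are coupled if and only if there is a non-zero Radon measure on $\GL_n(\R)$, invariant under $\Lambda$ on the right and under $\Lambda'$ on the left, whose support is compact modulo each of the two groups.
\end{prop}
\begin{proof}
Given such a measure, apply (\ref{eq:weights}) to a large compact subset of its support. Conversely, the sums $\sum_{g'\in\Lambda'}g'\varphi$ and $\sum_{g\in\Lambda}\varphi'g$ are Radon measures. By Definition \ref{def:coupled}, each is invariant under both groups. Their supports are $\Lambda'C$ and $C\Lambda$, where $C=\operatorname{supp}\varphi$, and by invariance each support contains the other.
\end{proof}

\begin{cor}
Two non-unimodular GBS groups of rank $n$ with discrete amenable holonomy groups are UME if and only if they are QI. This applies to all non-unimodular HNN extensions of $\Z^n$ over subgroups of finite index.
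\end{cor}
\begin{proof}
Suppose that the groups are QI. If one is solvable, both are amenable and \cite{Sh} applies. Otherwise, by \cite{Wh2} we may assume that $\Lambda\subset\Lambda'C$ and $\Lambda'\subset C^{-1}\Lambda$ with $C$ compact. The closure $\Sigma$ of $\Lambda'\Lambda$ is then compact modulo each group. The amenable group $\Lambda$ preserves a probability measure on $\Lambda'\backslash\Sigma$. Its lift to $\Sigma$ satisfies the condition of Proposition \ref{prop:discrete}, and Theorem \ref{thm:main} applies. For a non-unimodular HNN extension, $\Lambda$ is cyclic and is mapped injectively by $|\det|$ onto a discrete group, so it is discrete.
\end{proof}

\subsection{What is not covered}
The obstruction of \S\ref{sec:drift} also applies to unimodular groups, but our converse does not, since their networks are not compressible. In rank $n\ge2$ we make no claim about the classification up to $L^p$-ME for finite $p$. Vertex groups may be exponentially distorted, and then $L^p$-integrability of the coupling does not ensure that the induced cocycle $B$ is integrable.

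\end{document}
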